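# Bourgain's exponent 13/84 for Hecke L-functions of arbitrary number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $L(\frac12,\chi)\ll C(\chi)^{13/84+\varepsilon}$ for Hecke characters of any fixed number field whose ramification lies in a fixed finite set of places. In particular, $\zeta_K(\frac12+it)\ll |t|^{13n/84+\varepsilon}$ for every number field $K$ of degree $n$, improving Heath-Brown's exponent $n/6$ of 1988. For Dirichlet characters modulo powers of a fixed prime, we improve Milićević's exponent $0.1645\ldots$ to $13/84=0.1547\ldots$, and the bound is hybrid in $q$ and $t$.

## 1. Introduction

Let $K$ be a number field of degree $n$, and let $\chi$ be a unitary Hecke character of $K$ with analytic conductor $C(\chi)$. The Lindelöf hypothesis predicts $L(\frac12,\chi)\ll C(\chi)^\varepsilon$. Convexity gives the exponent $1/4$, and $1/6$ is called the Weyl exponent.

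**Previous results.**

* Bourgain [B] proved $\zeta(\frac12+it)\ll|t|^{13/84+\varepsilon}$. Through factorisation, his method gives the exponent $13n/84$ for $\zeta_K$ when $K/\mathbb Q$ is abelian.
* For general $K$, the best bound known to us is Heath-Brown's $\zeta_K(\frac12+it)\ll|t|^{n/6+\varepsilon}$ [HB]. Söhne [S] extended it to Grössencharacters.
* For unrestricted conductors, the exponent $3/16$ is due to Yang [Y]. The exponent $1/6$ is known over $\mathbb Q$ [PY], and for cube-free conductors over totally real fields [BFW].
* For Dirichlet characters modulo $q=p^k$ with $p$ fixed, Milićević [M] proved $L(\frac12,\chi)\ll q^{0.1645\ldots+\varepsilon}$. He asked for stronger versions, and for a bound that is sub-Weyl in both $q$ and $t$.
* A zero-free half-plane $\Re s>\sigma_0$ gives the exponent $(2\sigma_0-1)/4$ by convexity. For the recent half-planes of [O] and [Liu] this is about $0.187$, which exceeds $1/6$.

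**New results.**

**Theorem 1.** *Let $K$ be a number field and $S$ a finite set of places. For every unitary Hecke character $\chi$ of $K$ that is unramified at the finite places outside $S$,*
$$L(\tfrac12,\chi)\ll_{K,S,\varepsilon}C(\chi)^{13/84+\varepsilon}.$$

The archimedean parameters and the conductor exponents in $S$ may vary independently. Applying the theorem to $\chi|\cdot|^{it}$ gives the following special cases.

**Corollary 2.**

1. *For every number field $K$ of degree $n$, we have $\zeta_K(\frac12+it)\ll_{K,\varepsilon}(1+|t|)^{13n/84+\varepsilon}$.*
2. *If all prime factors of $q$ lie in a fixed finite set, then every Dirichlet character modulo $q$ satisfies $L(\frac12+it,\chi)\ll(q(1+|t|))^{13/84+\varepsilon}$.*
3. *A holomorphic newform $f$ with complex multiplication, of weight $k$ and fixed level, satisfies $L(\frac12+it,f)\ll(k+|t|)^{13/42+\varepsilon}$.*

For $\zeta(s)$ itself we recover Bourgain's bound. Unlike [M], we do not track the dependence on the primes in $S$.

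**Method.** We start from an idea of Holowinsky, Munshi and Qi [HMQ, §6]. If a phase in several variables is almost separable, its Hessian stays almost diagonal under differencing and Poisson summation. The one-variable theory of exponential sums can then be run with separate parameters in each variable.

A Hecke character has a separable phase in the coordinates of $\prod_{v\in S}K_v$. The lattice of summation is not a product in these coordinates, but units allow us to balance the parameters at all places. This yields exponent pairs over any ring of $S$-integers (§3).

We then carry the same principle through the Bombieri–Iwaniec method [BI]. Section 4 proves Bourgain's twelfth moment estimate over $S$-integers, adapting his bilinear scheme. Section 5 treats the second spacing problem, using the divisor bound and a version of Huxley's resonance curves [Hu].

## 2. Notation

Enlarge $S$ so that it contains the archimedean places and the primes dividing $2\operatorname{disc}K$, and so that the ring $R$ of $S$-integers is a principal ideal domain. Put
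$$K_S=\prod_{v\in S}K_v,\qquad |x|=\prod_{v\in S}|x_v|_v,$$
with normalised absolute values. Thus $|h|=\#(R/hR)$ for $0\ne h\in R$. Let $\psi$ be the standard additive character of $K_S$. Then $R$ is a lattice of covolume 1 for the self-dual measure, and it is its own annihilator under $\psi(xy)$.

Throughout, $Z$ is large and $\eta>0$ is small and fixed. For real numbers, $a\lesssim b$ means $a\ll_\varepsilon Z^\varepsilon b$.

A *scale* is an element $L\in K_S^\times$ with $Z^{-O(1)}\le|L_v|_v\le Z^{O(1)}$ for all $v$. It is *large* if $|L_v|_v\ge Z^c$ for all $v$ and some fixed $c>0$. We write $x\preccurlyeq L$, or $x=O(L)$, if $|x_v|_v\ll|L_v|_v$ at **every** place. We write $x\approx L$ if also $L\preccurlyeq x$. Real powers and maxima of scales are taken place by place, up to $\approx$. For $x$ near 1, however, $x^\sigma$ and $\log x$ denote the usual power series. "Near 1" always means in a sufficiently small fixed neighbourhood of 1.

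We use three standard facts.

**(F1)** If $|L|\asymp|L'|$, then $L'\approx eL$ for some $e\in R^\times$.

**(F2)** Every point of $K_S$ is within $O(1)$ of $R$. A box $x+O(L)$ contains $O(1+|L|)$ points of $R$, and $O(1+|L||Q|^2)$ fractions $a/q$ with $a,q\in R$ and $q\preccurlyeq Q$. If $|L|\gg1$, a suitable box $O(L)$ contains $\gg|L|$ points of $R$.

**(F3)** For $0\le c\le1$ we have $\sum_{0\ne h\in R,\ h\preccurlyeq L}|h|^{-c}\lesssim|L|^{1-c}$. A nonzero element of $R$ has $\lesssim1$ factorisations $h_1h_2$ with $h_i\in R$ and $h_i\preccurlyeq L$.

Here (F1) is the $S$-unit theorem. Fact (F2) follows from (F1) and cocompactness, since distinct fractions differ by an element of norm $\gg|Q|^{-2}$. Fact (F3) follows from the corresponding statements for ideals, since an ideal has $O((\log Z)^{\#S})$ generators in a box $O(L)$.

A *weight* is a function $W=\prod_vW_v$ in a fixed bounded subset of $C_c^\infty(K_S)$. That is, its support and archimedean derivatives are uniformly bounded, and it is invariant under a fixed open subgroup at the finite places. Fourier transforms of weights have a common integrable majorant.

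## 3. Exponent pairs over $R$

Let $\sigma\ne0$ be rational. A *phase of order $\sigma$* is a tuple $\phi=(\phi_v)$ of power series on fixed small discs about 1 such that
$$\phi_v'(x)=x^{-\sigma}+O(Z^{-c})$$
for some fixed $c>0$. Errors in power series are measured in the norm $\sum|a_j|r^j$, where $r$ is the radius of the disc. We may shrink the discs finitely many times.

Define $x_\omega$ by $\phi'(x_\omega)=\omega$, and put $\phi^*(\omega)=\omega x_\omega-\phi(x_\omega)$. Since $(\phi^*)'(\omega)=x_\omega$, the analytic inverse function theorem shows that $\phi^*$ is a phase of order $1/\sigma$.

**Lemma 3.** *Let $T$ be large and let $W$ be a weight supported near 1. For each fixed $A$ there is a weight $W^*$, supported in $\phi'(\operatorname{supp}W)$, such that*
$$\int W(x)\psi\big(T(\phi(x)-\omega x)\big)dx=|T|^{-1/2}W^*(\omega)\psi(-T\phi^*(\omega))+O\Big(Z^{-A}\prod_v(1+|\omega_v|_v)^{-A}\Big).$$

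*Proof.* The integral is a product of local integrals. At archimedean places, use stationary phase with parameters and integration by parts [Hö, Theorems 7.7.1 and 7.7.6]. At a complex place the real Hessian is nondegenerate because $\phi_v''\ne0$.

At a finite place, omit $v$ and split the integral into discs of radius $c|T|^{-1/2}$, on which the phase is linear. Only discs with $|\phi'(x)-\omega|\ll|T|^{-1/2}$ contribute. Hence the integral vanishes unless $\omega\in\phi'(\operatorname{supp}W)$. In that case it can be restricted to $|x-x_\omega|\le C|T|^{-1/2}$, where $W$ is constant and terms of degree at least three do not affect $\psi$. It equals
$$W(x_\omega)\psi(-T\phi^*(\omega))\int_{|y|\le C|T|^{-1/2}}\psi(T\phi''(x_\omega)y^2/2)\,dy.$$
The last integral is $O(|T|^{-1/2})$. It does not depend on $\omega$, since $\phi''(x_\omega)/\phi''(1)$ is the square of a unit. ∎

For a Schwartz function $F$ on $K_S$, put
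$$\|F\|=\sup_{x,\xi\in K_S}\Big|\sum_{h\in R}F(x+h)\psi(\xi h)\Big|.$$
Poisson summation and Fourier inversion give
$$\|\widehat F\|=\|F\|,\qquad \|FV\|\le\|\widehat V\|_{L^1}\|F\|.\tag{1}$$

Consider $F(x)=W(x/M)\psi(T\phi(x/M))$. Here $\phi$ has order $\sigma>0$, the weight $W$ is supported in a fixed compact subset of the interior of its discs, $M$ is a scale, and $|T_v|_v\le Z^{O(1)}$. We allow $T_v=0$. Put
$$m=|M|\ge1,\qquad\tau=\prod_v\max(1,|T_v|_v).$$
Call $(\kappa,\lambda)\in[0,\frac12]\times[\frac12,1]$ an *exponent pair for $R$* if all such $F$ satisfy
$$\|F\|\lesssim(\tau/m)^\kappa m^\lambda+m\tau^{-1/2}.\tag{2}$$

**Theorem 4.** *If $(\kappa,\lambda)$ is an exponent pair for $R$, then so are*
$$A(\kappa,\lambda)=\Big(\frac{\kappa}{2\kappa+2},\frac{\kappa+\lambda+1}{2\kappa+2}\Big),\qquad B(\kappa,\lambda)=\big(\lambda-\tfrac12,\kappa+\tfrac12\big).$$
*In particular, $(\frac16,\frac23)=AB(0,1)$ and $(\frac19,\frac{13}{18})=ABA^2B(0,1)$ are exponent pairs for $R$.*

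*Proof.* The pair $(0,1)$ comes from (F2). By a partition of unity and rescaling, we may assume that $W$ is supported near 1.

We may also assume that $T$ is large. To see this, replace each $T_v$ with $|T_v|_v<Z^\eta$ by some $T_v'$ with $|T'_v|_v\asymp Z^\eta$. If $W_1$ is a weight equal to 1 on $\operatorname{supp}W$, the Fourier transform of $W_1\psi((T-T')\phi)$ has $L^1$ norm $\ll Z^{O(\eta)}$. By (1), the replacement costs $Z^{O(\eta)}$. From now on $\tau=|T|$.

*Process B.* Lemma 3 and (1) give $\|F\|\ll m\tau^{-1/2}\|F^*\|$, up to a negligible error. Here $F^*$ has the same form as $F$, with $(M,T,\phi)$ replaced by $(T/M,-T,\phi^*)$. Estimating $F^*$ trivially gives
$$\|F\|\ll\tau^{1/2}+m\tau^{-1/2}.\tag{3}$$
This suffices if $\tau<m$. Otherwise, (2) applied to $F^*$ gives $\|F\|\lesssim(\tau/m)^{\lambda-1/2}m^{\kappa+1/2}$.

*Process A.* Put $D=m^{(2\kappa+1-\lambda)/(\kappa+1)}\tau^{-\kappa/(\kappa+1)}$. The first term of the required bound is $mD^{-1/2}$. If $\tau\le m^{3/2}$, this is at least $\tau^{1/2}$ because $\lambda\ge\frac12$, so (3) suffices. If $D\le1$ or $m\le Z^\eta$, the trivial bound suffices. In the remaining case,
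$$1<D\le m^{1/2}\le\tau/m.$$
Choose $H\approx MT^{-c}$ with $\tau^c=m/D$. Then $|H|\asymp D$, the scale $M/H$ is large, and $TH/M\succcurlyeq1$. Shifting by $\asymp D$ elements of $R$ that are $O(H)$ and applying Cauchy's inequality gives
$$\|F\|^2\ll\frac{m^2}D+\frac mD\sum_{0\ne h\preccurlyeq H}\|F(\cdot+h)\overline F\|.$$
We have
$$T\big(\phi(x+h/M)-\phi(x)\big)=-\sigma(Th/M)\phi_h(x),$$
where $\phi_h$ is a phase of order $\sigma+1$. The corresponding parameter $\tau_h$ satisfies $\tau|h|/m\ll\tau_h\ll\tau D/m$. By (2) and (F3),
$$\|F\|^2\lesssim m^2/D+m^{1+\lambda}(\tau D/m^2)^\kappa+m^{5/2}(\tau D)^{-1/2}.$$
The second term equals the first. The third is no larger, because $D\le\tau/m$. ∎

## 4. The first spacing problem

Fix nested partitions of each $K_v$ into dyadic intervals, dyadic squares, or cosets of ideals. A *cell* is a product of such sets.

### 4.1 Two tools

The first is the reduction of Bourgain and Guth [BG], in a product setting. Subdivide every factor of a cell $I$ through $r$ generations. Call two of the resulting small cells *transverse* if their projections are neither equal nor adjacent at any place.

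**Lemma 5.** *If $G_J$ depends additively on the cell $J$, then*
$$|G_I|\le C\max_J|G_J|+C_r\max_{I_1,I_2\text{ transverse}}|G_{I_1}G_{I_2}|^{1/2}.$$
*Here $J$ runs over the cells obtained by subdividing $I$ through $r$ generations at a nonempty set of places, and $C$ is independent of $r$. The same holds for a single field $K_v$.*

*Proof.* Let there be $n_r$ small cells, and let $I_1$ maximise $|G_{I_1}|$ among them. If some $I_2$ transverse to $I_1$ has $|G_{I_2}|\ge|G_{I_1}|/n_r$, the second term suffices. Otherwise the cells transverse to $I_1$ contribute at most $|G_{I_1}|$ in total. By inclusion–exclusion over the places, the union of the other small cells is a signed sum of $O(1)$ cells $J$. ∎

The second tool is the Bourgain–Demeter decoupling theorem for the parabola [BD]. We need it over every $K_v$, so we include the short argument of [Li] and [GLYZ]. In this lemma, $|\cdot|$ is the absolute value of $K_v$, taken to be the ordinary modulus if $K_v=\mathbb C$.

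**Lemma 6.** *Let $s$ run through a $\delta$-separated subset of the unit disc of $K_v$. Let $f_s$ be Schwartz functions on $K_v^2$ with Fourier support in $\{|\xi_1-s|\le\delta,\ |\xi_2-\xi_1^2|\le\delta^2\}$. Then*
$$\Big\|\sum f_s\Big\|_6\ll_\varepsilon\delta^{-\varepsilon}\Big(\sum\|f_s\|_6^2\Big)^{1/2}.$$

*Proof.* Let $D(\delta)$ be the best constant. Suppose that $D(\delta)\ll\delta^{-\vartheta}$ with $\vartheta>0$; the triangle inequality supplies some such $\vartheta$. By affine rescaling of the parabola, a subfamily of diameter at most $d$, where $d\ge\delta$, has constant $\ll(d/\delta)^\vartheta$.

For a subfamily $I$, put $f_I=\sum_{s\in I}f_s$ and $E_I=\sum_{s\in I}\|f_s\|_6^2$. Fix $c_0>0$. Let $\mathcal M(b)$ be the best constant in
$$\int|f_I|^2|f_{I'}|^4\le\mathcal M(b)E_IE_{I'}^2$$
for $\operatorname{dist}(I,I')\ge c_0$ and $\operatorname{diam}I'\le\delta^b$. Hölder's inequality gives $\mathcal M(1)\ll\delta^{-6\vartheta}$.

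Let $b\le\frac12$ and $s'\in I'$. The linear form $\xi_2-2s'\xi_1$ is $O(\delta^{2b})$ on the Fourier support of $|f_{I'}|^4$. Split $I$ into groups $J$, using cells whose diameter is at most, and comparable to, $\delta^{2b}$. Choose $s_J\in J$. On the Fourier support of $f_J$ the same form equals
$$(s_J-s')^2-s'^2+O(\delta^{2b}).$$
Since $|s_J-s'|\ge c_0$, each $f_J$ is orthogonal to all but $O(1)$ of the others with respect to $|f_{I'}|^4dx$. Therefore
$$\int|f_I|^2|f_{I'}|^4\ll\sum_J\int|f_J|^2|f_{I'}|^4\le\sum_J\Big(\int|f_{I'}|^2|f_J|^4\Big)^{1/2}\Big(\int|f_{I'}|^6\Big)^{1/2}.$$
Thus $\mathcal M(b)\ll\mathcal M(2b)^{1/2}\delta^{-3\vartheta(1-b)}$. By induction, $\mathcal M(b)\ll\delta^{-6\vartheta+3\vartheta jb}$ for $b=2^{-j}$.

Take the least $j$ with $3\vartheta j\ge14$; then $b<\vartheta$. Any $I'$ splits into $O(\delta^{-2b})$ groups of diameter at most $\delta^b$, at a cost $O(\delta^{-8b})$. So all pairs at distance at least $c_0$ satisfy
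$$\int|f_If_{I'}|^3\ll\delta^{6b-6\vartheta}(E_I+E_{I'})^3.$$
Lemma 5 and rescaling now give $D(\delta)\le CD(\delta')+C_r\delta^{b-\vartheta}$ for some $\delta'\gg2^r\delta$. For $r$ sufficiently large, iteration yields $D(\delta)\ll\delta^{b-\vartheta}$. The gain $b$ is bounded below when $\vartheta$ is, so the infimum of the admissible $\vartheta$ is zero. ∎

### 4.2 A counting form of decoupling

Let $\mathcal A$ be a finite set. For a function $g$ on $\mathcal A$, write
$$[g]=g(a_1)+g(a_2)+g(a_3)-g(a_4)-g(a_5)-g(a_6).$$
A *system* is a list of boundedly many conditions $|[g]|_v\le\Delta$, each $g$ taking values in some $K_v$. Equations are included by taking the tolerance $\Delta$ small enough. Let $\mathcal N(\mathcal A)$ be the number of solutions.

By Cauchy's inequality, $\mathcal N(\mathcal A)$ is comparable to the sum, over cells of the size of the tolerances, of the squared number of triples whose sums lie in the cell. This has two consequences, which also hold with twelve variables.

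**(a)** Multiplying the tolerances of a $K_S$-valued condition by $\Lambda\succcurlyeq1$ increases $\mathcal N$ by a factor $O(|\Lambda|)$.

**(b)** Let $\mathbf g$ be the list of functions in the system. Then
$$\mathcal N(\mathcal A)\asymp\int\Big|\sum_{a\in\mathcal A}\psi(x\cdot\mathbf g(a))\Big|^6|\varphi(x)|^6dx.$$
Here $\widehat\varphi\ge0$ is a bump function adapted to a small multiple of the box of tolerances, and $\int|\varphi|^6=1$.

**Lemma 7.** *Let $y:\mathcal A\to K_S$ be $O(1)$, and let $d\preccurlyeq1$ be a scale. Suppose every solution satisfies $[y],[y^2]\preccurlyeq d^2$. Then*
$$\mathcal N(\mathcal A)\lesssim|d|^{-3}\max_J\mathcal N(y^{-1}(J)),$$
*where $J$ runs over cells of size $d$.*

*Proof.* Fix $v$, and append to the system the two implied inequalities at $v$. The number of solutions is unchanged, but the integral in (b) acquires two new variables. For fixed values of the old variables, apply Lemma 6 in the new ones, after splitting the cells $J_v$ into $O(1)$ separated families. Minkowski's inequality in the old variables gives
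$$\mathcal N(\mathcal A)^{1/3}\lesssim\sum_{J_v}\mathcal N(y_v^{-1}(J_v))^{1/3}.$$
On the right we have discarded the appended inequalities, which only increases the counts. Repeat at the other places. There are $O(|d|^{-1})$ cells in all. ∎

### 4.3 The twelfth moment

**Proposition 8.** *Let $H\succcurlyeq1$ be a scale and $U$ a small fixed neighbourhood of 1. The number of $(h_1,\dots,h_{12})\in(R\cap HU)^{12}$ with*
$$\sum\pm h_i=\sum\pm h_i^2=0,\qquad\sum\pm(h_i/H)^{3/2}\preccurlyeq H^{-2},\qquad\sum\pm(h_i/H)^{1/2}\preccurlyeq H^{-1}$$
*is $\lesssim|H|^6$. Here six signs are positive and six are negative.*

*Proof.* **Reduction to transverse cells.** Express the count as a twelfth moment by (b). Fix a large $r$. Split $HU$ into $O_r(1)$ cells whose size is a sufficiently small multiple of $H$.

Apply Lemma 5 pointwise and repeatedly, stopping when a cell has volume at most 1 and hence $O(1)$ lattice points. There are $O(r^{-1}\log Z)$ steps, so the factors $C$ cost $Z^{O(1/r)}$. Up to this factor, the count is
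$$\ll1+\sum_\delta|\delta|^{-1}\max\mathcal N(I_1,I_2).$$
The sum runs over $O((\log Z)^{\#S})$ scales $\delta$ with $|\delta H|\gg1$, all of whose components are small in terms of $r$. The cells $I_1,I_2$ are transverse inside a cell $I$ of size $\delta H$. The quantity $\mathcal N(I_1,I_2)$ counts solutions with three variables of each sign in each $I_i$; we regard this as a system on $(R\cap I_1)\times(R\cap I_2)$. It suffices to prove
$$\mathcal N(I_1,I_2)\lesssim|\delta|^2|H|^6.\tag{4}$$

**Rescaling.** Choose $h_0\in R\cap I$, and put $x_0=h_0/H$ and $s=(h-h_0)/(\delta H)$. Let $r_3(s)$ and $r_4(s)$ be $(x_0+\delta s)^{3/2}$ and $(x_0+\delta s)^{1/2}$ with their quadratic Taylor polynomials removed. Then
$$r_3=-\tfrac1{16}x_0^{-3/2}\delta^3g_3,\qquad r_4+r_3/x_0=-\tfrac1{64}x_0^{-7/2}\delta^4g_4,$$
where $g_k(s)=s^k+O(\delta)$ as power series. The system implies
$$[s]=[s^2]=0,\qquad[g_3]\preccurlyeq\delta^{-3}H^{-2},\qquad[g_4]\preccurlyeq\delta^{-4}H^{-1},$$
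where the brackets include all twelve variables.

By (F1), we can choose a unit multiple $E$ of $\delta H$ with $1\preccurlyeq E\preccurlyeq\max(1,\delta H)$. Then $Es\in R$. Moreover $[g_3]\preccurlyeq\delta^{-1}E^{-2}$ and $[g_4]\preccurlyeq\delta^{-3}E^{-1}$; at places with $|(\delta H)_v|_v<1$ these bounds are automatic. By (a), $\mathcal N(I_1,I_2)\ll|\delta|^{-4}\mathcal N'$, where $\mathcal N'$ counts solutions of
$$[s]=[s^2]=0,\qquad[g_3]\preccurlyeq E^{-2},\qquad[g_4]\preccurlyeq E^{-1}.\tag{5}$$
Thus (4) follows from $\mathcal N'\lesssim|E|^6$. We may assume $|E|\ge Z^\eta$.

Let $\mathcal N_\lambda$ be the largest number of solutions of (5) when the variables from each $I_i$ are further restricted to a box of size $\ell=E^{-\lambda}$ in $s$. Write these variables as $s=s_i+\ell y_i$ with $y_i\preccurlyeq1$. Transversality gives $s_1-s_2\approx1$.

**The range $\eta\le\lambda\le\frac12$.** For each $g\in\{s,s^2,g_3,g_4\}$, Taylor's formula and (5) give
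$$\sum_{i=1}^2\Big(g'(s_i)\ell[y_i]+\tfrac12g''(s_i)\ell^2[y_i^2]\Big)\preccurlyeq\max(\ell^3,E^{-1}).$$
For the functions $s,s^2,s^3,s^4$, the matrix with rows $(g'(s_1),g''(s_1),g'(s_2),g''(s_2))$ has determinant a nonzero constant times $(s_1-s_2)^4$. As $\delta$ is small, our matrix has bounded inverse. Hence
$$[y_i],[y_i^2]\preccurlyeq\max(\ell,E^{-1}\ell^{-2}).$$
Applying Lemma 7 to $y_1$ and then to $y_2$ gives
$$\mathcal N_\lambda\lesssim|E|^{6(\lambda'-\lambda)}\mathcal N_{\lambda'}\tag{6}$$
with $\lambda'=\min(3\lambda/2,1/2)$.

**The range $\frac12+\eta\le\lambda\le1$.** The two equations in (5) give $[y_2]=-[y_1]$ and $[y_1]\preccurlyeq\ell$. So the element $E\ell[y_1]$ of $R$ has norm $\ll|E|^{-2\eta}$, and must vanish. Thus $[y_1]=[y_2]=0$ and $[y_2^2]=-[y_1^2]$. Since $g_3''(s_1)-g_3''(s_2)\approx1$, the condition on $g_3$ yields
$$[y_i^2]\preccurlyeq\max(\ell,E^{-2}\ell^{-2}).$$
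Lemma 7 now gives (6) with $\lambda'=\min(3\lambda/2,1)$.

Trivial subdivision takes us from $\mathcal N'$ to $\mathcal N_\eta$, and from $\mathcal N_{1/2}$ to $\mathcal N_{1/2+\eta}$, at a cost $|E|^{O(\eta)}$. The rest of the way to $\lambda=1$ takes $O_\eta(1)$ applications of (6). Finally, $\mathcal N_1\ll1$ because $Es\in R$. Hence $\mathcal N'\lesssim|E|^{6+O(\eta)}$, and $\eta$ is arbitrary. ∎

## 5. The Bombieri–Iwaniec method over $R$

**Proposition 9.** *Let $t,\xi\in K_S$ with $\prod_v\max(1,|t_v|_v)\asymp Z$. Let $M$ be a scale with $1\ll|M|\ll Z^{1/2+\eta}$, and let $W$ be a weight supported near 1. Put $f(x)=t\log(x/M)+\xi x$. Then, uniformly in $\xi$,*
$$\Sigma:=\sum_{n\in R}W(n/M)\psi(f(n))\ll|M|^{1/2}Z^{13/84+O(\eta)}.$$

In this section $\lesssim$ also absorbs factors $Z^{O(\eta)}$. As in the proof of Theorem 4, we may assume that $t$ is large, since that reduction only changes $\xi$.

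Write $|M|=|t|^\alpha$. We may assume $\alpha>0$. If $\alpha\le11/28$, the pair $(\frac19,\frac{13}{18})$ gives
$$\Sigma\lesssim|M|^{1/2}|t|^{(1+\alpha)/9}\le|M|^{1/2}|t|^{13/84}.$$
So assume $11/28\le\alpha\le\frac12+O(\eta)$. Multiplying $n$ by a unit, we may assume $M\approx t^\alpha$. Put
$$H_0=t^{1/14},\quad P=H_0^2,\quad X=P^2,\quad N=M/X,\quad Q_0=N/H_0,\quad Y=t/M^2.$$
All these scales are large, except perhaps $Y$, and $|Y|\gtrsim1$. We have
$$YQ_0^2\approx X,\qquad tN^3/M^3\approx P,\qquad MNY\approx PX^2.$$

Let $V$ be a weight of integral 1 with sufficiently small support about 0, and put $d\nu=du/|N|$. Then
$$\Sigma=\int\Sigma(u)\,d\nu,\qquad\Sigma(u)=\sum_nV\Big(\frac{n-u}N\Big)W(n/M)\psi(f(n)).$$
Only $u$ with $u/M$ near 1 contribute.

### 5.1 Rational approximation

Put $\theta_u=f''(u)=-t/u^2$. The lattice
$$\{(q/Q_0,\ Q_0(a-q\theta_u)):a,q\in R\}\subset K_S^2$$
has covolume 1, so it contains a nonzero vector $e_1=O(1)$. We may assume $e_1$ is primitive: divide by a greatest common divisor, normalised by (F1) to be $\succcurlyeq1$. Its denominator $q_1$ is nonzero because $Q_0$ is large. Let $\rho\preccurlyeq1$ be the scale given, at each place, by the larger coordinate of $e_1$.

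For a prescribed size of $\rho$ there are $O(|\rho Q_0|)$ choices of $q_1$. For each of them, the condition $q_1\theta_u\in R+O(\rho/Q_0)$ defines a set of measure $O(|\rho/Q_0|)$ in $K_S/R$. Also $\theta_u\preccurlyeq Y$ and $d\nu\asymp|Q_0|^2d\theta_u$. Therefore
$$\nu\{u:\rho(u)\approx\rho\}\ll|\rho|^2|Q_0|^2(1+|Y|)\lesssim|\rho|^2|X|.\tag{7}$$

Complete $e_1$ to a basis with $\det(e_1,e_2)=1$. Choose $d=(1,\pm1)$, with a sign at each place, such that $\det(e_1,d)\approx\rho$. By (F1), we can fix a prime element $\pi\in R$ with all $|\pi_v|_v$ larger than a suitable constant. Then
$$\pi d/\det(e_1,d)=\pi e_2+k_*e_1$$
for some $k_*\in K_S$. Choose $k\in R$ with $k-k_*\preccurlyeq1$ and $\pi\nmid k$, replacing $k$ by $k+1$ if necessary. The vector $\pi e_2+ke_1$ is primitive, and both its coordinates are $\approx1/\rho$. This gives coprime $a,q\in R$ with
$$q\approx Q_0/\rho,\qquad a/q-\theta_u\approx Q_0^{-2}.$$
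These choices can be made measurably in $u$.

Put $\theta=a/q$ and $z=M(-\theta/Y)^{-1/2}$, so that $f''(z)=\theta$. Then $y_0:=u-z\approx N$.

Divide the $u$ into $\lesssim1$ classes such that, within a class, $\rho$ has a fixed size, and $q/Q$ and $y_0/y_*$ are near 1 for fixed scales $Q\approx Q_0/\rho$ and $y_*\approx N$. From now on $\nu$ is restricted to one class. Put
$$H=tQy_*^2/M^3\approx H_0/\rho.$$

### 5.2 Poisson summation

Put $\mu=t/z^3$ and $\beta=f'(z)-\theta z$. With $y=n-z$,
$$f(n)=\text{const}+\frac{an^2}{2q}+\beta y+\frac{\mu y^3}3+\text{remainder}.$$
As a power series in $y/N$, the remainder is $O(t/X^4)=O(1)$. We absorb it into the weight.

Write $q\beta=b+\kappa$ with $b\in R$ and $\kappa\preccurlyeq1$, and let $a\bar a\equiv1\pmod q$. Since $2\in R^\times$,
$$\sum_{r\bmod q}\psi\Big(\frac{ar^2/2+hr}q\Big)=\mathfrak g\,\psi\Big(-\frac{\bar ah^2}{2q}\Big),$$
where $\mathfrak g$ is independent of $h$ and has modulus $|q|^{1/2}$. Apply Poisson summation modulo $q$, and write the dual variable as $h+b$. Up to a factor of modulus 1,
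$$\Sigma(u)=\frac{|y_0|}{|q|^{1/2}}\sum_{h\in R}\psi(x_1h+x_2h^2)\int W_u(x)\,\psi\Big(\mu y_0^3\Big(\frac{x^3}3-\frac{h-\kappa}{H_u}x\Big)\Big)dx.$$
Here $W_u$ is a weight supported near 1, the scale $H_u=\mu qy_0^2$ has $H_u/H$ near 1, and
$$x_1=-\frac{\bar ab+z}q,\qquad x_2=-\frac{\bar a}{2q}.$$

Since $\mu y_0^3\approx P$ is large, Lemma 3 applies with $\sigma=-2$. The resulting phase is $x_3((h-\kappa)/H)^{3/2}$, where $x_3=-\frac23\mu y_0^3(H/H_u)^{3/2}\approx P$. Using $\mu^2=-\theta^3/t$, we find
$$x_3^4=-\frac{16\,tH^6}{81(aq)^3}.\tag{8}$$
Expand the phase to first order in $\kappa$, and put $x_4=-3x_3\kappa/(2H)$. The remainder is a power series in $h/H$ of size $O(P/H^2)=O(1)$, so it too can be absorbed into the weight.

Define
$$G(x)=\sum_{h\in R\cap HU}\psi\big(x_1h+x_2h^2+x_3(h/H)^{3/2}+x_4(h/H)^{1/2}\big).$$
The amplitude is $\asymp|N||P|^{-1/2}|Q|^{-1/2}\asymp|\rho Q_0|^{1/2}$. Removing the weight by Fourier inversion, we obtain, up to a negligible error,
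$$|\Sigma(u)|\ll|\rho Q_0|^{1/2}\int\big|G\big(x(u)+(\omega/H,0,0,0)\big)\big|\,w(\omega)\,d\omega,\tag{9}$$
where $w$ is a fixed integrable function.

### 5.3 The double large sieve

Let $\mathcal B$ be the $\nu\times\nu$ measure of the pairs $(u,u')$ satisfying
$$x_1-x_1'\in R+O(H^{-1}),\quad x_2-x_2'\in R+O(H^{-2}),\quad x_3-x_3'\preccurlyeq1,\quad x_4-x_4'\preccurlyeq1.\tag{10}$$

The frequencies of $G^6$ are $O(H,H^2,1,1)$. Let $\varphi$ be the indicator function of a box about 0 whose sides are a small multiple of $(H^{-1},H^{-2},1,1)$, normalised to have integral 1. Then $|\widehat\varphi|\ge\frac12$ at these frequencies. Hence $G^6=\varphi*G^\sharp$, where $G^\sharp$ is obtained by multiplying the coefficients of $G^6$ by bounded numbers.

All points $x(u)$, and their translates in (9), lie in
$$\Omega=(K_S/R)^2\times O(H^2)\times O(H).$$
Proposition 8 gives $\int_\Omega|G^\sharp|^2\lesssim|H|^9$. The periodisation of $\int\varphi(x(u)-x)\,d\nu$ in $x_1,x_2$ has squared $L^2$ norm $\ll|H|^3\mathcal B$. By Cauchy's inequality,
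$$\int|G(x(u))|^6d\nu\lesssim|H|^6\mathcal B^{1/2},$$
and the same holds for each translate in (9).

We shall prove
$$\mathcal B\lesssim|\rho|^{-2}|X|.\tag{11}$$
Assuming this, (7), (9) and Hölder's inequality bound the contribution of our class by
$$|\rho Q_0|^{1/2}\big(|\rho|^2|X|\big)^{5/6}|H|\big(|\rho|^{-2}|X|\big)^{1/12}\asymp|\rho|\,|Q_0|^{1/2}|H_0||X|^{11/12}.$$
Since $|\rho|\ll1$, this is
$$\ll|M|^{1/2}|t|^{-5/28+1/14+11/42}=|M|^{1/2}|t|^{13/84},$$
as Proposition 9 requires.

### 5.4 The second spacing problem: proof of (11)

A fraction $\theta$ determines $z$, and so confines $u$ to a set of $\nu$-measure $O(1)$. It therefore suffices to count the pairs $(\theta,\theta')$ that arise in (10).

Choose the representative $\bar a'$ so that $\bar a/q-\bar a'/q'\preccurlyeq H^{-2}$. Define $\bar q$ by $a\bar a-q\bar q=1$, and similarly $\bar q'$. Put
$$\begin{pmatrix}A&B\\C&D\end{pmatrix}=\begin{pmatrix}a'&\bar q'\\q'&\bar a'\end{pmatrix}\begin{pmatrix}a&\bar q\\q&\bar a\end{pmatrix}^{-1}\in\mathrm{SL}_2(R).$$
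This matrix and $\theta$ determine $\theta'$. We have $C=q'\bar a-q\bar a'\preccurlyeq Q^2/H^2\approx Q_0^2/P$. Consequently
$$D=q'/q-C\theta\preccurlyeq P,\qquad A=q/q'+C\theta'\preccurlyeq P,\qquad B=a'/q-A\theta\preccurlyeq PY.$$
The ratio $a'q'/(aq)$ is near 1. By (8) and (10), it equals $1+O(1/P)$. Since $a'q'/q^2=(A\theta+B)(C\theta+D)$, this says
$$AC\theta^2+2BC\theta+BD\preccurlyeq Y/P.\tag{12}$$

**Case 1: $BC\ne0$.** The polynomial in (12) has discriminant $-4BC$. At each place, (12) confines $\theta$ to at most two discs of size $Y/(P\sqrt{BC})$. For $A\ne0$, this follows by factoring over the algebraic closure, as $\theta$ cannot be much closer to both roots than they are to each other. For $A=0$ it is immediate, since $BC=-1$.

By (F2), each matrix gives $O(1+|YQ^2/P||BC|^{-1/2})$ fractions. By (F3), the entries $A,D$ determine $B,C$ in $\lesssim1$ ways, because $BC=AD-1$. The total is therefore
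$$\lesssim\sum_{\substack{A,D\preccurlyeq P\\AD\ne1}}\Big(1+\frac{|YQ^2/P|}{|AD-1|^{1/2}}\Big)\lesssim|P|^2+|YQ^2|\ll|\rho|^{-2}|X|.$$
Here there are $O(|P|)$ terms with $AD=0$, and we grouped the others by the value of $AD$ and used (F3).

**Case 2: $B=0$, $C\ne0$.** Then $A$ is a unit, and (12) gives $|C|\ll|YP|^{-1}$. This is impossible for large $Z$, since $|C|\ge1$.

**Case 3: $C=0$.** Then $D=q'/q$ lies in $R$ and is near 1, so $D=A=1$. Thus
$$q'=q,\qquad\bar a'=\bar a,\qquad\theta'=\theta+B,\qquad B\preccurlyeq Y/P.$$
If $B=0$, (F2) gives $O(|YQ^2|)=O(|\rho|^{-2}|X|)$ fractions. Fix $B\ne0$. We now use the two remaining conditions in (10).

The condition on $x_1$ gives $j\in R$ with
$$z'-z=j+O(Q/H),\qquad l:=(b'-b+aj)/q\in R.$$
The conditions on $x_3$ and $x_4$ give $\kappa'-\kappa\preccurlyeq H/P$.

Regard $z$ and $\beta$ as functions of $\theta$, so that $d\beta/d\theta=-z$, and put $\Phi(\theta)=\beta(\theta+B)-\beta(\theta)$. Since $Q/H\approx N/P$, we obtain
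$$\Phi'(\theta)+j\preccurlyeq N/P,\qquad\Phi(\theta)+j\theta-l\preccurlyeq1/N.\tag{13}$$
Put $L_0=BM/(2Y)$ and $\theta=-Yx$. The formula $z=Mx^{-1/2}$ and the bound $B/Y\preccurlyeq1/P$ show that
$$\Phi(\theta)=L_0Y\phi(x),$$
where $\phi$ is a phase of order $3/2$. Set
$$\delta=\max(BP/Y,1/X)\preccurlyeq1,\qquad L=\delta M/P.$$
Then $LY\approx\delta X^2/N$, and $|L|\gg|M/Y|$ is large.

Call a place $v$ *regular* if $|(BPX/Y)_v|_v$ exceeds a sufficiently large constant. Define $\Psi(j)$ to be $-L_0Y\phi^*(j/L_0)$ at regular places and $0$ at the others. We claim that
$$j\preccurlyeq L,\qquad\Psi(j)-l\preccurlyeq1/(\delta N),\tag{14}$$
and that $j$ confines $\theta$ to a box of size $Y/(\delta X)$.

At a regular place, $L_0\approx L$. With $\omega=j/L_0$, the first condition in (13) reads $\phi'(x)-\omega=O(1/(\delta X))$. Hence $\omega$ is near 1 and $x-x_\omega=O(1/(\delta X))$. Taylor's formula at the critical point gives
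$$\Phi(\theta)+j\theta=\Psi(j)+O\big(LY/(\delta X)^2\big)=\Psi(j)+O\big(1/(\delta N)\big).$$
At any other place, $\delta\approx1/X$. There (13) gives $j=O(L)$ and $l=O(LY)=O(1/(\delta N))$, while $\theta=O(Y)=O(Y/(\delta X))$. This proves the claim.

By (F2), each $j$ therefore corresponds to $O(|\rho|^{-2}|\delta|^{-1})$ fractions $\theta$.

It remains to count the $j$. Put $\Lambda=\delta P/N$. Since $\alpha\ge11/28$, we have $P\preccurlyeq N^2$, and so $\Lambda\preccurlyeq\delta N$. Majorise the condition $\Lambda(\Psi(j)-l)\preccurlyeq1$ by a nonnegative function with compactly supported Fourier transform, and apply Poisson summation in $l$. The number of $j$ is bounded by a sum of $O(1)$ expressions
$$\frac1{|\Lambda|}\sum_{\substack{k\in R\\k\preccurlyeq\Lambda}}\Big|\sum_{j\in R}W_1(j)\psi(k\Psi(j))\Big|.$$
Here $W_1\ge0$ is a translated weight at scale $L$, supported where $j/L_0$ is near 1 at the regular places.

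The term $k=0$ contributes $\ll|L/\Lambda|=|N|^2$.

For $k\ne0$, use Theorem 4 with the pair $(\frac16,\frac23)$. The phase $\phi^*$ has order $2/3$. At the non-regular places we take $T_v=0$, and translation there does not change $\|\cdot\|$. At those places $kLY=O(1)$, so
$$\tau\asymp\prod_v\max(1,|(kLY)_v|_v).$$
As $kLY\preccurlyeq XY$ and $XY$ is large, we have $|kLY|\ll\tau\ll|XY|$. By (2) and (F3), the terms with $k\ne0$ contribute
$$\lesssim|M/P|^{1/2}|XY|^{1/6}+|L/(\Lambda Y)|^{1/2}\asymp|t|^{\alpha/6+1/7}+|N||Y|^{-1/2}.$$
This is $\lesssim|N|^2\asymp|t|^{2\alpha-4/7}$, because $\alpha\ge11/28>30/77$.

Thus there are $\lesssim|N|^2$ values of $j$ for each $B$. Using $|\delta|\gg|BP/Y|$ and (F3), all $B\ne0$ together contribute
$$\lesssim|\rho|^{-2}|N^2Y/P|\sum_{0\ne B\preccurlyeq Y/P}|B|^{-1}\lesssim|\rho|^{-2}|X|.$$
This proves (11), and with it Proposition 9. ∎

## 6. Proof of Theorem 1

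Let $Z=C(\chi)$, which we may assume is large. The approximate functional equation ([Ha, Theorem 2.1]; see also [IK, §5.2]) and a smooth dyadic partition give
$$L(\tfrac12,\chi)\ll Z^\eta\Big(1+\sup_{w,\ 1\le m\le Z^{1/2+\eta}}m^{-1/2}\Big|\sum_{\mathfrak a}\chi(\mathfrak a)w(\mathrm N\mathfrak a/m)\Big|\Big),$$
where $w$ ranges over a bounded subset of $C_c^\infty(\mathbb R)$ with supports in $[\frac12,2]$. When $\chi=|\cdot|^{it}$, the polar terms contribute $O(1)$.

Write $\mathfrak a=\mathfrak d\mathfrak b$, with $\mathfrak d$ supported in $S$ and $\mathfrak b$ prime to $S$. Since $\sum_{\mathfrak d}(\mathrm N\mathfrak d)^{-1/2}$ converges, it suffices to treat the sum over $\mathfrak b$. These ideals correspond to nonzero $n\in R$ modulo units, with
$$\mathrm N\mathfrak b=|n|,\qquad\chi(\mathfrak b)=\overline{\chi_S(n)},\qquad\chi_S=\prod_{v\in S}\chi_v.$$
By (F1), there is a fixed $\omega\in C_c^\infty(K_S^\times)$ with $\sum_{e\in R^\times}\omega(ex)=1$ for $\frac12\le|x|\le2$. Choosing a scale $M$ with $|M|=m$, the sum becomes
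$$\sum_{n\in R}\overline{\chi_S(n)}\,w(|n/M|)\,\omega(n/M).$$

The logarithm is a local isomorphism at each place. Hence there is $t\in K_S$ such that $\overline{\chi_S(x)}=\psi(t\log x)$ for $x$ near 1. Moreover $\max(1,|t_v|_v)$ is comparable to the local analytic conductor of $\chi_v$, so $\prod_v\max(1,|t_v|_v)\asymp Z$.

Split $\omega$ into $O(1)$ pieces of small support, and absorb the centre of each piece into $M$. Insert a product weight $W$, supported near 1 and equal to 1 on that piece. Remove the remaining smooth factor by Fourier inversion. What remains is an average, of bounded total mass, of the sums in Proposition 9. Hence
$$L(\tfrac12,\chi)\ll Z^{13/84+O(\eta)}.$$
Since $\eta$ is arbitrary, the theorem follows. ∎
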